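\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\LIS}{\mathrm{LIS}}

\title{Plane and strong-Baxter permutations:\\ exact exponents for longest increasing subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of magnitude of the longest increasing subsequence in two families of permutations defined by vincular patterns. It is $n^{5/8}$ for a uniform plane permutation of size $n$. For a uniform strong-Baxter permutation it is $n^{\alpha}$, where $\alpha=0.8787\ldots$ is an explicit transcendental number.

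Both results are cases of a theorem on plane bipolar orientations with general face weights. If the associated quadrant walk has correlation $-\cos\theta$, then the longest directed path in an orientation of size $n$ has order $n^{\pi/(2\pi-2\theta)}$, with no logarithmic correction. Every $\theta\in(0,\pi/2)$ occurs. To prove this, we cut orientations into slices along longest paths, and show that the two generating functions of slices cancel the kernel of the walk. The exponent is then read from the angle at the double point of the kernel curve.
\end{abstract}

\section{Introduction}

This article is about increasing subsequences in two families of pattern-avoiding permutations, the \emph{plane} and the \emph{strong-Baxter} permutations. The enumeration of both was studied by Bouvel, Guerrini, Rechnitzer and Rinaldi~\cite{BGRR}.

We underline the entries of a vincular pattern that have to be adjacent. For instance, $\sigma$ contains $2\underline{14}3$ if $\sigma_j<\sigma_i<\sigma_k<\sigma_{j+1}$ for some $i<j<j+1<k$. A permutation is \emph{plane} if it avoids $2\underline{14}3$, and \emph{semi-Baxter} if it avoids $2\underline{41}3$. It is \emph{Baxter} if it avoids $2\underline{41}3$ and $3\underline{14}2$, and \emph{strong-Baxter} if it avoids $3\underline{41}2$ as well. We write $\LIS(\sigma)$ for the length of a longest increasing subsequence of $\sigma$.

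We say that random variables $V_n\geq1$ have \emph{exact order $n^\alpha$}, where $0<\alpha<1$, if there are $c,C>0$ such that, for all large $n$ and all $\lambda\geq1$,
\begin{equation}\label{eq:order}
\PP(V_n\geq\lambda n^\alpha)\leq Ce^{-c\lambda^{1/(1-\alpha)}}
\qquad\text{and}\qquad
\PP(V_n\leq n^\alpha/\lambda)\leq Ce^{-c\lambda^{1/\alpha}}.
\end{equation}
All moments of $V_n/n^\alpha$, positive and negative, are then bounded. In particular $\EE V_n\asymp n^\alpha$.

\begin{thm}\label{thm:perm}
Let $\xi=0.5698\ldots$ be the real root of $\xi^3=(1-\xi)^2$.
\begin{enumerate}
\item[(i)] For a uniform plane permutation of size $n$, $\LIS$ has exact order $n^{5/8}$.
\item[(ii)] For a uniform strong-Baxter permutation of size $n$, $\LIS$ has exact order $n^\alpha$, where
\[\alpha=\frac{\pi}{2\arccos\frac{\xi-1}{2}}=0.8787\ldots\]
This number is transcendental.
\end{enumerate}
\end{thm}

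For unrestricted permutations $\LIS$ is close to $2\sqrt n$, but much less is known for relatives of the Baxter family. Strong-Baxter and semi-Baxter permutations converge to skew Brownian permutons~\cite{Bor}, and their $\LIS$ is $o(n)$~\cite{BGS}. A power law is conjectured for samples of any skew Brownian permuton~\cite{BDG}, and it has been established for the Brownian separable permutons~\cite{ABBDS}. Borga and Gwynne~\cite{BG} obtained the exponent $3/4$ for longest directed paths in bipolar-oriented triangulations, and suggested strong-Baxter permutations as a further problem.

The survey~\cite{BFW} singles out a curve of parameters of skew Brownian permutons, which contains the Baxter and strong-Baxter points but not the semi-Baxter one, and attaches an exponent to each point of that curve. We therefore claim no priority for the value of the strong-Baxter exponent. We know of no earlier proof of either part of Theorem~\ref{thm:perm}.

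\smallskip

Our main result is Theorem~\ref{thm:main}, from which Theorem~\ref{thm:perm} follows. It gives the exponent of the longest directed path for bipolar orientations with general face weights, in terms of a single angle $\theta$. Figure~\ref{fig:table} summarizes the cases that we work out. We do not prove convergence in distribution, and for semi-Baxter permutations we obtain only a lower bound (Proposition~\ref{prop:semi}).

\begin{figure}[ht]
\centering
\begin{tabular}{llcc}
family & statistic & $\theta$ & exponent\\ \hline
weighted bipolar orientations & longest directed path & any in $(0,\pi/2)$ & $\pi/(2\pi-2\theta)$\\
generic rectangulations & tallest stack & $\arccos(7/8)$ & $0.5958\ldots$\\
plane permutations & $\LIS$ & $\pi/5$ & $5/8$\\
strong-Baxter permutations & $\LIS$ & $\arccos((1-\xi)/2)$ & $0.8787\ldots$
\end{tabular}
\caption{Exponents obtained in this article.}\label{fig:table}
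\end{figure}

Section~\ref{sec:review} reviews bipolar orientations and their encoding by walks. Section~\ref{sec:height} states and proves the general theorem. Sections~\ref{sec:plane} and~\ref{sec:strong} apply it to plane and to strong-Baxter permutations, respectively.

\section{Bipolar orientations and tandem walks}\label{sec:review}

By a \emph{map} we always mean a plane bipolar orientation: a connected plane multigraph, acyclically oriented, with one source and one sink. These two \emph{poles} are distinct and lie on the outer face. Edges are drawn upwards.

We use the following standard facts (see~\cite{FNS,KMSW}). The incoming edges of a vertex are consecutive, and so are ordered from left to right. An inner face is bounded by two directed paths, its left and right \emph{sides}. It has \emph{type} $(i,j)$ if these have $i+1$ and $j+1$ edges. The map itself has a left and a right \emph{boundary}, which may touch. It has \emph{outer type} $(a,b)$ if these have $a+1$ and $b+1$ edges. The \emph{height} $H(\m)$ of a map $\m$ is the number of edges of a longest directed path.

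\medskip

A \emph{word} is a sequence of steps, each of which is either $\SE=(1,-1)$ or a \emph{face step} $(-i,j)$ with $i,j\geq0$. The sum of its first $t$ steps is denoted $(X_t,Y_t)$. A word builds a plane graph as follows. We maintain a doubly infinite directed path, the \emph{frontier}, with one \emph{active} edge, called $e_t$ after $t$ steps. At time $0$ the graph consists of the frontier alone.
\begin{itemize}
\item A step $\SE$ makes the next edge of the frontier active. The vertex between the two edges is said to be \emph{passed}.
\item A step $(-i,j)$ glues a face of type $(i,j)$ to the right of the frontier. Its left side consists of the active edge and the $i$ edges below it. Its right side is new, and replaces the left side in the frontier. The lowest new edge becomes active.
\end{itemize}

\begin{proposition}[Kenyon, Miller, Sheffield and Wilson~\cite{KMSW}]\label{prop:kmsw}
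Keeping the edges $e_0,\dots,e_n$ gives a bijection from the words of length $n$ that lead from $(0,a)$ to $(b,0)$ inside $\NN^2$ to the maps of outer type $(a,b)$ with $n+1$ edges. Steps $\SE$ correspond to non-polar vertices, and steps $(-i,j)$ to inner faces of type $(i,j)$.
\end{proposition}

Two properties of the construction hold for all words.
\begin{enumerate}
\item[(F1)] Let $t\geq s$. As long as $X$ has not gone below $X_s$, the tail of $e_s$ is on the frontier, $X_t-X_s$ edges below the tail of $e_t$. A frontier vertex lying $k\geq0$ edges above the head of $e_s$ remains $k+Y_t-Y_s$ edges above the head of $e_t$, until this number reaches $-1$ and the vertex is passed.
\item[(F2)] If the head of $e_s$ is the tail of $e_t$, then $s<t$ and this vertex is passed at a time in $(s,t]$. Indeed, a vertex moves from above the active edge to below it only by being passed, and never moves back.
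\end{enumerate}

For a word $u$ of length $n$, let $D(u)$ be the length of a longest directed path made of edges among $e_1,\dots,e_n$. The graph formed by $e_{s+1},\dots,e_t$ depends only on the corresponding factor of the word. By (F2), it meets any directed path in a subpath. Hence
\begin{equation}\label{eq:sub}
\max(D(u),D(v))\leq D(uv)\leq D(u)+D(v).
\end{equation}
Again by (F2), $D(u)$ exceeds the number of steps $\SE$ in $u$ by at most $1$. If $u$ encodes $\m$, then $D(u)\leq H(\m)\leq D(u)+1$.

\medskip

We also need estimates for walks in the quadrant. Call a point of $\NN^2$ \emph{free} for a random walk if, from there, the walk can reach points with both coordinates arbitrarily large without leaving $\NN^2$.

\begin{proposition}[Denisov and Wachtel~\cite{DW}, Theorems 1, 3 and 6]\label{prop:dw}
Let $(Z_n)$ be a centered random walk on $\mathbb Z^2$ whose steps have an exponential moment and correlation $-\cos\theta$. Assume that the differences of its steps generate $\mathbb Z^2$. Let $\tau$ be its exit time from $\NN^2$, and $\nu=\pi/\theta$. Let $y$ be free for the walk, and $y'$ be free for the reversed walk. Then, for some $c,c'>0$,
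\[\PP_y(\tau>n)\sim c\,n^{-\nu/2},\qquad \PP_y(\tau>n,\ Z_n=y')\sim c'\,n^{-\nu-1}.\]
Under $\PP_y(\,\cdot\mid\tau>n)$, the vector $Z_n/\sqrt n$ converges to a law with positive density on the open quadrant.
\end{proposition}

In dimension one, a non-constant centered walk of finite variance stays non-negative for $t$ steps with probability $\asymp t^{-1/2}$; see~\cite[Chapters XII and XVIII]{Feller}.

\section{The height of bipolar orientations}\label{sec:height}

\subsection{The model, earlier work, and the main theorem}

\begin{definition}
A \emph{regular law} is a probability distribution giving mass $p$ to $\SE$ and mass $p_{i,j}$ to $(-i,j)$, which is centered, has an exponential moment, and is such that the differences of the face steps in its support generate $\mathbb Z^2$. Its \emph{angle} is the number $\theta\in(0,\pi)$ for which $X_1$ and $Y_1$ have correlation $-\cos\theta$.
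\end{definition}

Since $\EE X_1Y_1=-p-\sum ij\,p_{i,j}<0$, we have $\theta<\pi/2$. From now on a regular law is fixed, and $c,C$ denote positive constants that may change from line to line. We set
\[\beta=1-\frac\theta\pi,\qquad \alpha=\frac1{2\beta}=\frac{\pi}{2(\pi-\theta)}.\]
The weight $w(\m)$ of a map is the probability of its word. Thus $w(\m)$ has a factor $p$ for each non-polar vertex and a factor $p_{i,j}$ for each inner face of type $(i,j)$. We allow two notions of \emph{size}:
\begin{enumerate}
\item[(E)] the number of edges;
\item[(V)] the number of non-polar vertices, provided that $p_{i,j}=0$ whenever $ij=0$.
\end{enumerate}

\begin{thm}\label{thm:main}
Fix a regular law of angle $\theta$. Let $(0,a)$ be free for its walk, and $(b,0)$ be free for the reversed walk. Among the maps of outer type $(a,b)$ and size $n$, choose $\m_n$ with probability proportional to $w$. Then $H(\m_n)$ has exact order $n^{\pi/(2\pi-2\theta)}$.
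\end{thm}

Every $\theta\in(0,\pi/2)$ occurs. Indeed, regular laws form a convex set. They approximate the law $p=p_{1,1}=1/2$, where $\cos\theta=1$, and the law $p_{k,0}=p_{0,k}=p/k=1/(k+2)$, where $\cos\theta=1/(k+1)$. In the parametrization $\theta=\pi\gamma^2/4$ of Liouville quantum gravity, the exponent is $2/(4-\gamma^2)$, for all $\gamma\in(0,\sqrt2)$.

The closest earlier work is~\cite{BG}. It treats triangulations, where $\theta=\pi/3$, in infinite volume and under Boltzmann distributions. Borga and Gwynne cut along longest paths to show that a Busemann function has independent increments. They find its tail from a recursion and a reflection symmetry. See~\cite{BGW} for shortest directed paths in maps decorated by a spanning tree.

We also cut along longest paths, but we need no symmetry. Our decomposition, given in Subsection~\ref{sec:slices}, adapts the geodesic slices of Bouttier and Guitter~\cite{BoGu}; slices of two kinds also appear in work of Albenque and Bouttier on hypermaps. Subsection~\ref{sec:results} states what follows from it, and Subsection~\ref{sec:proofs} contains the proofs.

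\subsection{Functional equations for slices}\label{sec:slices}

The \emph{label} $\ell(v)$ of a vertex of a map is the length of a longest directed path from the source to $v$. If $v$ is not the source, its \emph{parent edge} is the leftmost edge $u\to v$ with $\ell(u)=\ell(v)-1$. Parent edges form a spanning tree, and $\Gamma(v)$ denotes the path of this tree from the source to $v$. Labels and parent edges are characterized by a local condition:
\begin{enumerate}
\item[$(*)$] The source has label $0$, and every other vertex has one parent edge. The label increases by at least $1$ along every edge, by exactly $1$ along a parent edge, and by at least $2$ along an edge that enters a vertex to the left of its parent edge.
\end{enumerate}

\begin{definition}
An \emph{$A$-slice} is a map whose boundaries share no vertex but the poles, and in which every boundary edge is a parent edge, except possibly the last edge of the right boundary. That edge is the \emph{base}. A \emph{$B$-slice} is defined in the same way, its base being the last edge of the left boundary. If the base is $u\to v$, the slice has \emph{depth} $\ell(u)$ and \emph{rise} $\ell(v)-\ell(u)$.
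\end{definition}

The single edge is the \emph{trivial} slice of both kinds, with depth $0$ and rise $1$. In any other slice the base is not a parent edge. So a non-trivial $B$-slice has rise at least $2$.

\medskip
\noindent\emph{Cutting.} Each edge $e=(u\to v)$ of a map is the base of a slice. If $e$ is a parent edge, we take the trivial slice. Otherwise the paths $\Gamma(u)e$ and $\Gamma(v)$ agree up to some vertex $s$, and meet again only at $v$. They enclose a map with source $s$, which contains the parent edges of all its other vertices. By $(*)$, this map is a slice of rise $\ell(v)-\ell(u)$. It is an $A$-slice if $e$ is to the right of the parent edge of $v$, and a $B$-slice if $e$ is to its left.

\medskip
\noindent\emph{Gluing.} Start from a directed path $\Gamma_0$ and a sequence of $k$ $A$-slices. For $r=1,\dots,k$, glue the $r$th slice to the left of $\Gamma_{r-1}$, identifying its right boundary without the base with a final segment of $\Gamma_{r-1}$. Let $\Gamma_r$ be $\Gamma_{r-1}$ with this segment replaced by the left boundary of the slice. This is possible exactly when each depth is at most the length of $\Gamma_0$ plus the sum of the previous rises.

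We call the result a \emph{fan} on $\Gamma_0$. Its left boundary is $\Gamma_k$, and its right boundary is $\Gamma_0$ followed by the $k$ bases. We only glue parent edges to parent edges, and the source of a new slice receives no new incoming edge. Hence $(*)$ holds in the fan, with the parent edges of the slices and their labels suitably shifted. Cutting therefore recovers the slices.

Conversely, let $u_0,\dots,u_k$ be a directed path in a map, none of whose edges enters a vertex to the left of its parent edge. The slices of these edges form the fan on $\Gamma(u_0)$ with $\Gamma_r=\Gamma(u_r)$. Fans of $B$-slices are glued to the right of $\Gamma_0$, and have the corresponding properties.

Call a sequence of slices \emph{admissible} if each depth is at most the sum of the previous rises.

\begin{proposition}\label{prop:dec}
There are bijections, preserving inner faces and their types, between:
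\begin{enumerate}
\item[(i)] maps of outer type $(a,b)$ and height $h$, and pairs made of an admissible sequence of $b+1$ $A$-slices and an admissible sequence of $a+1$ $B$-slices, each of total rise $h$;
\item[(ii)] non-trivial $A$-slices of rise $k\geq1$, and triples made of a face of some type $(i,j)$, a sequence of $i+1$ $A$-slices and a sequence of $j$ $B$-slices, where the first sequence rises by $k$ more than the second;
\item[(iii)] $B$-slices of rise $k\geq2$, and triples made of a face of some type $(i,j)$, a sequence of $i$ $A$-slices and a sequence of $j+1$ $B$-slices, where the second sequence rises by $k$ more than the first.
\end{enumerate}
There is no condition on depths in (ii) and (iii).
\end{proposition}

\begin{proof}
Let $N$ denote the sink.

(i) Each edge of the right boundary is the rightmost incoming edge of its head. So the slices of these edges form a fan of $A$-slices on the one-vertex path at the source. This fan fills the part of the map to the right of $\Gamma(N)$. Likewise the left boundary gives a fan of $B$-slices, which fills the part to the left. Conversely, two such fans of total rise $h$ can be glued along their last paths, and $(*)$ holds in the result.

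(ii) Let $f$ be the inner face to the left of the base, $(i,j)$ its type, and $o$ its bottom vertex. The base $v\to N$ is the last edge of the right side of $f$. Each edge of the left side is the rightmost incoming edge of its head, apart from the base, which is not a parent edge. Each of the first $j$ edges of the right side is the leftmost incoming edge of its head. We thus obtain a fan of $i+1$ $A$-slices and a fan of $j$ $B$-slices, both on $\Gamma(o)$. Their last paths are $\Gamma(N)$ and $\Gamma(v)$, that is, the left boundary and the right boundary without the base. So the two fans and $f$ make up the whole slice.

Conversely, glue the two given sequences to the left and to the right of a sufficiently long path. Add an edge from the end of the path of $B$-bases to the end of the path of $A$-bases. It closes a face of type $(i,j)$, and is the rightmost incoming edge of the sink. So $(*)$ holds if and only if the label increases along it, that is, $k\geq1$. Finally, delete the common initial segment of the two boundaries. As paths of a tree do not meet again once they have separated, what remains is an $A$-slice. The two constructions are inverse to each other.

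(iii) The argument is the same. The added edge is now the leftmost incoming edge of the sink, so $(*)$ requires $k\geq2$.
\end{proof}

Let $q(\m)$ be the product of $p^ip_{i,j}$ over the inner faces of $\m$, where $(i,j)$ is the type of the face. A vertex off the right boundary is interior to the left side of exactly one inner face. Hence $w(\m)=p^bq(\m)$ for outer type $(a,b)$.

Give an $A$-slice $\m$ the weight $p\,q(\m)$, and a $B$-slice the weight $q(\m)$. Let $\tilde A(z)$ and $\tilde B(z)$ be the corresponding generating functions, where $z$ marks the rise. For the moment their coefficients lie in $[0,\infty]$. Put
\[W(x,y)=\sum_{i,j\geq0}p_{i,j}x^iy^j,\qquad \tilde W(z)=W\big(\tilde A(z),\tilde B(1/z)\big).\]
Parts (ii) and (iii) of Proposition~\ref{prop:dec} give
\begin{equation}\label{eq:AB}
\tilde A(z)=pz+\big[\tilde A(z)\tilde W(z)\big]_{\geq1},\qquad
\tilde B(1/z)=z^{-1}+\big[\tilde B(1/z)\tilde W(z)\big]_{\leq-2},
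\end{equation}
where the brackets keep the indicated powers of $z$. Let $U_{k,h}$ (resp. $V_{k,h}$) be the total weight of admissible sequences of $k$ $A$-slices (resp. $B$-slices) of total rise $h$. Part (i) gives
\begin{equation}\label{eq:UV}
\sum_{\substack{\m\text{ of outer type }(a,b)\\ H(\m)=h}}p\,w(\m)=U_{b+1,h}\,V_{a+1,h}.
\end{equation}
We write $U_h=\sum_kU_{k,h}$ and $V_h=\sum_kV_{k,h}$.

\subsection{Asymptotic results}\label{sec:results}

The link between slices and the walk is the function
\[K(x,y)=\frac p{xy}+W(x,y)=\EE\big[x^{-X_1}y^{Y_1}\big].\]
The equation $K=1$ is that of the kernel curve of the walk.

\begin{proposition}\label{prop:kernel}
There is $z_0>0$ such that $A(z)=\tilde A(z_0z)$ and $B(z)=\tilde B(z/z_0)$ are probability generating functions. They satisfy
\begin{equation}\label{eq:kernel}
K\big(A(z),B(1/z)\big)=1\qquad\text{for }|z|=1.
\end{equation}
Moreover, $\liminf_{h\to\infty}(z_0^hU_h)^{1/h}\geq1$.
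\end{proposition}

Since the walk is centered, the kernel curve has a double point at $(1,1)$. Its two tangents there determine the singularities of $A$ and $B$.

\begin{proposition}\label{prop:sing}
There are $c_A,c_B>0$ such that $1-A(z)\sim c_A(1-z)^\beta$ and $1-B(z)\sim c_B(1-z)^\beta$ as $z$ increases to $1$.
\end{proposition}

From this we deduce the order of $D$ for words with no quadrant constraint.

\begin{proposition}\label{prop:free}
Let $D_m$ be the value of $D$ on a word of $m$ independent steps. For all $m\geq1$ and $\lambda>0$,
\begin{align}
\PP(D_m\leq m^\alpha/\lambda)&\leq Ce^{-c\lambda^{1/\alpha}},\label{eq:low}\\
\PP(D_m\geq\lambda m^\alpha)&\leq Ce^{-c\lambda^{1/(1-\alpha)}}.\label{eq:up}
\end{align}
\end{proposition}

The last ingredient compares a quadrant walk with an unconstrained one. Given $n$, let $n_1=\lceil n/2\rceil$. For each power of two $m<n_1$, the two \emph{windows of scale $m$} are the integer interval $(m,\min(2m,n_1)]$ and its image under $t\mapsto n+1-t$. The windows cover $\{2,\dots,n-1\}$.

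\begin{lemma}\label{lem:window}
In the setting of Proposition~\ref{prop:dw}, suppose that the $t$th increment is a fixed function of the $t$th term of an i.i.d.\ sequence. There is $C$ such that, for all large $n$ and every event $F$ depending only on the terms in one window,
\[\PP_y(F\mid\tau>n,\ Z_n=y')\leq C\sqrt{\PP(F)}.\]
\end{lemma}

\subsection{Asymptotic results: proofs}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
We first find a circle on which all series converge. If $\m$ has outer type $(a,b)$, then $p\,w(\m)$ is the probability that the walk from $(0,a)$ follows the word of $\m$ and then leaves $\NN^2$ by a step $\SE$. For fixed $a$ these events are disjoint. A map of height $h$ has $0\leq a<h$, so eq.~\eqref{eq:UV} gives
\begin{equation}\label{eq:poly}
U_hV_h\leq h.
\end{equation}

Let $\mathcal A$ be a finite set of $A$-slices containing the trivial one, and let $z_{\mathcal A}>0$ be the point where its generating polynomial equals $1$. Let $d$ be the largest depth in $\mathcal A$. Any sequence of slices of $\mathcal A$ becomes admissible when preceded by $d$ trivial slices. By the renewal theorem,
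\begin{equation}\label{eq:renew}
\liminf_{h\to\infty} U_h^{1/h}\geq1/z_{\mathcal A}.
\end{equation}
The same holds for $V_h$ and a finite set $\mathcal B$ of $B$-slices. By eq.~\eqref{eq:poly}, $z_{\mathcal A}z_{\mathcal B}\geq1$.

Let $z_0=\inf_{\mathcal A}z_{\mathcal A}$. Then $z_0>0$, and $1/z_0\leq z_{\mathcal B}$ for all $\mathcal B$. Hence $\tilde A(z_0)\leq1$ and $\tilde B(1/z_0)\leq1$. The last claim of the proposition follows from eq.~\eqref{eq:renew}.

All Laurent series in eq.~\eqref{eq:AB} thus converge absolutely for $|z|=z_0$. We now separate positive and negative powers, as in the kernel method. The two equations can be written
\[\tilde A(z)(1-\tilde W)=pz-[\tilde A(z)\tilde W]_{\leq0},\qquad
\tilde B(1/z)(1-\tilde W)=z^{-1}-[\tilde B(1/z)\tilde W]_{\geq-1}.\]
Multiply the first by $\tilde B(1/z)$, which is $z^{-1}$ plus lower powers. The result is $p$ plus negative powers of $z$. Multiply the second by $\tilde A(z)$, which has only positive powers. The result has no negative power. The two products are equal, so
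\[\tilde A(z)\,\tilde B(1/z)\,(1-\tilde W(z))=p.\]
This is eq.~\eqref{eq:kernel}. In particular $K(A(1),B(1))=1$. The law is centered and not supported on a line. So Jensen's inequality gives $K(x,y)>1$ for all positive $(x,y)\neq(1,1)$. Therefore $A(1)=B(1)=1$.
\end{proof}

From now on, we multiply the weight of an $A$-slice of rise $k$ by $z_0^k$, and that of a $B$-slice by $z_0^{-k}$. Both sets of weights become probability distributions. We keep the notation $U,V$ for the new weights. Eq.~\eqref{eq:UV} is unchanged, and $\liminf U_h^{1/h}\geq1$.

\begin{proof}[Proof of Proposition~\ref{prop:sing}]
We treat eq.~\eqref{eq:kernel} as a Wiener--Hopf problem. For $0<|t|\leq\pi$, put $u=1-A(e^{it})$ and $v=1-B(e^{-it})$. Both have positive real part, since the trivial slices have positive weight. Both tend to $0$ with $t$.

Let $\delta_1^2$ and $\delta_2^2$ be the variances of $X_1$ and $Y_1$. Expanding $K$ at $(1,1)$ turns eq.~\eqref{eq:kernel} into
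\[\delta_1^2u^2+2\delta_1\delta_2\cos\theta\;uv+\delta_2^2v^2=O(|u|^3+|v|^3).\]
This forces $|u|\asymp|v|$ for small $t$. The polynomial $\zeta^2+2\zeta\cos\theta+1$ has the simple roots $e^{\pm i\pi\beta}$, so $\delta_1u/(\delta_2v)$ is within $O(|u|)$ of one of them. By continuity, it is the same root for all small $t>0$. With principal logarithms, $|\mathrm{Im}(\log u-\log v)|<\pi$. Hence, for some fixed $\varepsilon=\pm1$,
\begin{equation}\label{eq:jump}
\log u-\log v=\log(\delta_2/\delta_1)-i\varepsilon\pi\beta+O(|u|)\qquad(t\to0^+).
\end{equation}

On the unit disc, define
\[\Lambda_A(z)=\log(1-A(z))-\varepsilon\beta\log(1-z),\]
and define $\Lambda_B$ likewise. These analytic functions vanish at $0$ and have bounded imaginary parts, so they belong to the Hardy space $H^2$. Let $g(t)=\Lambda_A(e^{it})-\Lambda_B(e^{-it})-\log(\delta_2/\delta_1)$. We have $\log(1-e^{it})-\log(1-e^{-it})=i(t-\pi)$ for $0<t\leq\pi$, and $g(-t)=\overline{g(t)}$. By eq.~\eqref{eq:jump}, $g$ extends continuously to $t=0$, with
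\begin{equation}\label{eq:g}
g(t)=O\big(|t|+|1-A(e^{it})|\big).
\end{equation}
Extracting the positive Fourier modes of $g$ gives
\begin{equation}\label{eq:cauchy}
\Lambda_A(z)=\frac1{2\pi}\int_{-\pi}^{\pi}g(t)\,\frac{z}{e^{it}-z}\,dt.
\end{equation}
The same formula holds for $\Lambda_B$, with $-g(-t)$ in place of $g(t)$.

For $0<z<1$ we have $|e^{it}-z|\geq c(|t|+1-z)$. Since $g(t)\to0$ as $t\to0$, it follows that $\Lambda_A(z)=o(|\log(1-z)|)$. That is, $1-A(z)=(1-z)^{\varepsilon\beta+o(1)}$. The left-hand side tends to $0$, so $\varepsilon=1$.

Next, $|1-e^{ikt}|\leq3(1-e^{-k|t|})$ for every $k\geq1$. Hence
\[|1-A(e^{it})|\leq3\big(1-A(e^{-|t|})\big)=O(|t|^{\beta/2}).\]
By eq.~\eqref{eq:g}, $g(t)/t$ is integrable. Dominated convergence in eq.~\eqref{eq:cauchy} shows that $\Lambda_A(z)$ and $\Lambda_B(z)$ have finite limits as $z$ increases to $1$.
\end{proof}

For each half of Proposition~\ref{prop:free}, we apply eq.~\eqref{eq:UV} to maps with very long boundaries and compare exponential rates. This is what avoids logarithmic losses.

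\begin{proof}[Proof of Proposition~\ref{prop:free}, eq.~\eqref{eq:low}]
We claim that, for all $s,d\geq1$ and $0<z<1$,
\begin{equation}\label{eq:key1}
\PP(X_m\geq s,\ Y_m\leq0,\ D_m\leq d)\leq A(z)^s\,z^{-d}.
\end{equation}
For an integer $R$, let $F_R$ be the set of words of length $m$ that satisfy these three conditions and have $|X_t|,|Y_t|\leq R$ for all $t$. Take $u_1,\dots,u_k\in F_R$, and form the word $\SE^Ru_1\cdots u_k\,\SE^R$. Along it, $X$ is never below its initial value and $Y$ is never below its final value. So it encodes a map. The outer type $(a,b)$ of this map satisfies $b\geq ks$ and $1\leq a,b\leq(k+2)R$. By eq.~\eqref{eq:sub}, its height is at most $h_0=kd+2R+1$.

In eq.~\eqref{eq:UV} we have $V_{a+1,h}\leq1$. Dropping admissibility, we also have $\sum_{h\leq h_0}U_{b+1,h}\leq A(z)^{b+1}z^{-h_0}$. Therefore
\[p^{2R+1}\,\PP(F_R)^k\leq(k+2)^2R^2\,A(z)^{ks}\,z^{-kd-2R-1}.\]
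Take $k$th roots, and let $k$ and then $R$ tend to infinity. This proves eq.~\eqref{eq:key1}.

Choose $s=\sqrt m$ and $z=e^{-1/d}$. By Proposition~\ref{prop:sing}, the right-hand side of eq.~\eqref{eq:key1} is at most $\exp(1-c\sqrt m\,d^{-\beta})$. By the central limit theorem, $\PP(X_m\geq\sqrt m,\ Y_m\leq0)$ has a positive limit. So there are $c_0,C_0>0$ such that $\PP(D_{m_0}>d)\geq c_0$ for every $d\geq1$, where $m_0=\lceil C_0d^{1/\alpha}\rceil$. Using disjoint factors of length $m_0$ and eq.~\eqref{eq:sub}, we get
\[\PP(D_m\leq d)\leq(1-c_0)^{\lfloor m/m_0\rfloor}.\]
For $d=m^\alpha/\lambda$ this is eq.~\eqref{eq:low}. If $d<1$, the probability is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}, eq.~\eqref{eq:up}]
Consider an infinite word of independent steps, and the graph formed by all its edges $e_t$. Let $v_0,v_1,\dots$ be the vertices of the initial frontier, from the tail of $e_0$ upwards. By (F1), $v_k$ is passed at the first time $T_k$ when $Y=-k$, which is almost surely finite. Let $L_k$ be the length of a longest directed path from $v_0$ to $v_k$.

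\smallskip
\noindent\emph{Step 1: a bound on $L_k$.} By (F2), $L_k$ depends only on the first $T_k$ steps. A path from $v_0$ to $v_k$ can be followed by one from $v_k$ to $v_{2k}$, and so on. By the strong Markov property, $L_{rk}$ is at least a sum of $r$ independent copies of $L_k$. Hence, for $0<z<1$,
\begin{equation}\label{eq:fekete}
\EE z^{L_{rk}}\leq\big(\EE z^{L_k}\big)^r.
\end{equation}
Suppose that the word begins with the word of a map $\m$ whose left boundary has $k$ edges, followed by $\SE$. Then $L_k=H(\m)$. These events are disjoint, so eq.~\eqref{eq:UV} gives
\[\EE z^{L_k}\geq\sum_hV_{k,h}\,U_h\,z^h\geq\kappa\sum_hV_{k,h}\,z^{2h}.\]
Here $\kappa>0$ depends only on $z$; it exists because $U_h>0$ and $\liminf U_h^{1/h}\geq1$.

Restrict the last sum to sequences made of a fixed, sufficient number of trivial slices, followed by slices from a finite set $\mathcal B$. Letting $\mathcal B$ grow, we find $\liminf_k(\EE z^{L_k})^{1/k}\geq B(z^2)$. With eq.~\eqref{eq:fekete}, this gives $\EE z^{L_k}\geq B(z^2)^k\geq1-k(1-B(z^2))$ for every $k$. Take $z=e^{-1/d}$. By Markov's inequality and Proposition~\ref{prop:sing},
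\begin{equation}\label{eq:key2}
\PP(L_k\geq d)\leq C\,k\,d^{-\beta}\qquad(k,d\geq1).
\end{equation}

\smallskip
\noindent\emph{Step 2: a long factor lies between $v_0$ and $v_k$.} We track the edges reachable from $v_0$, in the manner of the coalescent walks of~\cite{BM}. Put $s_0=0$. Let $t_r$ be the first time after $s_r$ at which $X<X_{s_r}$. Let $s_{r+1}$ be the first time after $t_r$ at which $Y<Y_{t_r-1}$. The factors between consecutive times $s_r$ are i.i.d.

By (F1), for $s_r\leq t<t_r$ there is a directed path from the tail of $e_{s_r}$ to that of $e_t$. Also, the tail of $e_{s_{r+1}}$ is the head of $e_{t_r-1}$. By induction, all these edges $e_t$ are reachable from $v_0$. If moreover $t<T_k$, the frontier leads from $e_t$ to $v_k$, along edges that will all become active. Thus a factor indexed by times in $[s_r,t_r)$, and ending before $T_k$, has $D\leq L_k$.

We have $\PP(t_0>t)\asymp t^{-1/2}$ and $\PP(T_1>t)\asymp t^{-1/2}$. Step number $t_0$ is a face step; let $J$ be its second coordinate. Then
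\[\PP(J>j)\leq\PP(t_0>j^4)+j^4\,\PP(Y_1>j)=O(j^{-2}),\]
so $\EE J<\infty$. Given $J$, the time $s_1-t_0$ is a sum of $J+1$ copies of $T_1$. As $x\mapsto\min(x,t)$ is subadditive, we get $\EE\min(s_1,t)\leq C\sqrt t$, and then $\PP(s_r\geq t)\leq Cr/\sqrt t$.

Given $m\geq1$, let $\rho$ be the first index with $t_\rho-s_\rho>2m$. It is geometric, with mean $O(\sqrt m)$. We can choose $C_1,C_2,C_3$ in turn, independently of $m$, so that for $k=\lceil C_2\sqrt m\rceil$ each of the events
\[s_\rho+2m\leq C_1m,\qquad T_k>C_1m,\qquad L_k<C_3m^\alpha\]
has probability at least $5/6$. The second uses Kolmogorov's inequality, and the third uses eq.~\eqref{eq:key2} and $\alpha\beta=1/2$. When all three occur, the factor indexed by $(s_\rho+m,s_\rho+2m]$ has $D<C_3m^\alpha$.

The $2m$ steps following $s_\rho$ are distributed as the first $2m$ steps conditioned on $t_0>2m$. The event $t_0>m$ is independent of the last $m$ of these steps. Hence
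\[\frac12\leq\frac{\PP(t_0>m)}{\PP(t_0>2m)}\;\PP(D_m<C_3m^\alpha).\]
So $\PP(D_m<C_3m^\alpha)\geq c$ for all $m\geq1$.

\smallskip
\noindent\emph{Step 3: the tail.} By eq.~\eqref{eq:sub}, $D_m$ increases by $0$ or $1$ at each step. Let $N_k$ be the first time at which it equals $k$. By Step 2, $\PP(N_k\geq(k/C_3)^{1/\alpha})\geq c$. So there is $c_1\in(0,1]$ such that $\EE\exp(-N_kk^{-1/\alpha})\leq e^{-c_1}$ for all $k\geq1$.

Cut the word into successive factors, each ending as soon as its own value of $D$ reaches $k$. Their lengths are independent copies of $N_k$. If $D_m\geq h$, then by eq.~\eqref{eq:sub} at least $\lfloor h/k\rfloor$ factors are complete at time $m$. Thus
\[\PP(D_m\geq h)\leq\exp\big(mk^{-1/\alpha}-c_1\lfloor h/k\rfloor\big).\]
Let $h=\lambda m^\alpha$; we may assume $h\leq m$. Choose $k=\lceil(2m/(c_1h))^{\alpha/(1-\alpha)}\rceil$. The bound is then at most $\exp(1-c_1h/(2k))$, and $h/k\geq c\lambda^{1/(1-\alpha)}$.
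\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
By time reversal, we may assume that the window is $(m,\min(2m,n_1)]$. On the conditioning event, the last $\lfloor n/4\rfloor$ increments, read backwards from $y'$, stay in $\NN^2$. This has probability $O(n^{-\nu/2})$. Given these increments and the first $n_1$, the sum of the others is prescribed. By the local limit theorem, this has probability $O(1/n)$. Dividing by $\PP_y(\tau>n,Z_n=y')\asymp n^{-\nu-1}$, we see that it suffices to prove
\begin{equation}\label{eq:goal}
\PP_y(F,\ \tau>n_1)\leq Cn^{-\nu/2}\sqrt{\PP(F)}.
\end{equation}
The event $F$ is independent of $\{\tau>m\}$, which settles the case $m\geq n_1/4$. For $m<n_1/4$ we need two estimates.

First, for all $x\in\NN^2$ and $k\geq1$,
\begin{equation}\label{eq:unif}
\PP_x(\tau>k)\leq C(1+|x|)^\nu k^{-\nu/2}.
\end{equation}
Indeed, by Proposition~\ref{prop:dw}, for every large integer $r$ the walk from $y$ survives $r^2$ steps and ends in $[r,\infty)^2$ with probability at least $cr^{-\nu}$. Survival is monotone in the starting point. So, if also $r\geq|x|$, then $cr^{-\nu}\PP_x(\tau>k)\leq\PP_y(\tau>r^2+k)\leq Ck^{-\nu/2}$.

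Second, by independence, the $L^{2\nu}$ norm of $(Z_{2k}-Z_k)\mathbf 1_{\tau>k}$ is $O(k^{1/2}\,k^{-1/4})$. Summing over $k=1,2,4,\dots,m$ gives
\begin{equation}\label{eq:moment}
\EE_y\big[(1+|Z_{2m}|)^{2\nu}\,\mathbf 1_{\tau>m}\big]\leq Cm^{\nu/2}.
\end{equation}

Now apply the Markov property at time $2m$, with eq.~\eqref{eq:unif}. Then apply the Cauchy--Schwarz inequality, with eq.~\eqref{eq:moment}:
\[\PP_y(F,\ \tau>n_1)\leq Cn^{-\nu/2}\,\EE_y\big[\mathbf 1_F\mathbf 1_{\tau>m}(1+|Z_{2m}|)^\nu\big]
\leq Cn^{-\nu/2}\sqrt{\PP(F)\,\PP_y(\tau>m)\,m^{\nu/2}}.\]
This is eq.~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We group steps into i.i.d.\ \emph{letters}, so that a map of size $n+1$ becomes a quadrant walk of $n$ letters with fixed endpoints. In case (E), a letter is a single step.

In case (V), a letter is a possibly empty sequence of face steps followed by one $\SE$. The word of a map begins and ends with $\SE$, so removing its first step leaves $n$ letters. Within a letter, $X$ is smallest just before the last step, and $Y$ is smallest at one of the two ends. Thus, after translation by $(-1,0)$, the constraint is exactly that the walk of letters leads from $(0,a-1)$ to $(b-1,0)$ inside $\NN^2$. By Wald's identities, a letter is centered, and its covariance matrix is $1/p$ times that of a step. The angle is therefore still $\theta$. The other hypotheses of Proposition~\ref{prop:dw} are inherited from the steps.

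Proposition~\ref{prop:free} also holds for $m$ such letters. For eq.~\eqref{eq:low}, they contain at least $m$ steps. For eq.~\eqref{eq:up}, they contain at most $\lceil2m/p\rceil$ steps, except with probability $e^{-cm}$. This error is small enough: since $D\leq m+1$, only the values $\lambda\leq2m^{1-\alpha}$ matter.

In both cases, $H(\m_{n+1})$ differs by at most $2$ from the value of $D$ on the $n$ letters. For large $n$, one of the windows contains at least $n/8$ letters. Eqs.~\eqref{eq:sub} and~\eqref{eq:low} and Lemma~\ref{lem:window}, applied to that window, give the second bound in eq.~\eqref{eq:order}.

For the first bound, choose $\kappa>0$, independent of $n$, such that $2\kappa\sum_m(m/n)^{\alpha/2}\leq1/2$, where $m$ runs over the scales. Suppose that $H(\m_{n+1})\geq\lambda n^\alpha$ and that $n$ is large. By eq.~\eqref{eq:sub}, some window, of scale $m$ say, has
\[D\geq\kappa\lambda n^\alpha(m/n)^{\alpha/2}=\kappa\lambda(n/m)^{\alpha/2}\,m^\alpha.\]
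By eq.~\eqref{eq:up} and Lemma~\ref{lem:window}, this has probability at most
\[C\exp\big(-c\,\lambda^{1/(1-\alpha)}(n/m)^{\alpha/(2-2\alpha)}\big).\]
Summing over the powers of two $m<n_1$ completes the proof.
\end{proof}

\section{Plane and semi-Baxter permutations}\label{sec:plane}

Exact order is unaffected by a bounded change of $V_n$ or of $n$. It is also unaffected by conditioning on an event whose probability is bounded below. We use these facts in this section and the next.

\subsection{Increasing subsequences of plane permutations}

Add the points $(0,0)$ and $(n+1,n+1)$ to the diagram of a plane permutation $\sigma$ of size $n$, and draw the Hasse diagram of the coordinatewise order. Fusy, Narmanli and Schaeffer~\cite[Section 5]{FNS} show that this is a bijection onto the \emph{plane bipolar posets} with $n$ non-polar vertices. These are the maps whose inner faces all have types $(i,j)$ with $i,j\geq1$. The height of the image of $\sigma$ is $\LIS(\sigma)+1$.

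\begin{proof}[Proof of Theorem~\ref{thm:perm}(i)]
Let $\varphi=(1+\sqrt5)/2$ and $x=\varphi^{-2}$. Summing over $i\geq1$, we have $\sum x^i=1/\varphi$, $\sum ix^i=1$ and $\sum i^2x^i=\varphi(1+x)$. Hence
\[p=1/\varphi,\qquad p_{i,j}=x^{i+j}\quad(i,j\geq1)\]
is a regular law, with $\EE X_1^2=\EE Y_1^2=2$ and $\EE X_1Y_1=-\varphi$. So $\cos\theta=\varphi/2$, which gives $\theta=\pi/5$ and $\alpha=5/8$.

The words $\SE\,(-1,2k)\,\SE^k$ show that $(0,1)$ is free. Symmetrically, $(1,0)$ is free for the reversed walk. All plane bipolar posets of outer type $(1,1)$ with $n$ non-polar vertices have the same weight $p^nx^{2n-2}$. By Theorem~\ref{thm:main} in case (V), the height of a uniform one has exact order $n^{5/8}$.

Now take any plane bipolar poset with $n$ non-polar vertices, and join its poles by two new paths of length $2$, one on each side. This preserves the height. It is an injection into the posets of outer type $(1,1)$ with $n+2$ non-polar vertices. The image has probability at least $SB_n/SB_{n+2}$, where $SB_n$ is the number of plane permutations of size $n$. This ratio is bounded below, since $SB_n\asymp\varphi^{5n}n^{-6}$ by~\cite[Section 3.4]{BGRR}.
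\end{proof}

\begin{remark}
Generic rectangulations with $n$ rectangles correspond to plane bipolar posets with $n$ non-polar vertices, in which each face of type $(i,j)$ is decorated in one of $\binom{i+j-2}{i-1}$ ways. Their number is $\asymp(27/2)^nn^{-1-\pi/\arccos(7/8)}$~\cite{FNS}. The proof above applies with $p=2/3$ and $p_{i,j}=\binom{i+j-2}{i-1}3^{-i-j}$, for which $\cos\theta=7/8$. So, in a uniform generic rectangulation, the largest number of rectangles in a stack (each resting on the previous one) has exact order $n^\alpha$ with $\alpha=\pi/(2\arccos(-7/8))$.
\end{remark}

\subsection{A lower bound for semi-Baxter permutations}

Plane and semi-Baxter permutations have a common generating tree~\cite[Section 3.2]{BGRR}, and this defines a bijection between the two families.

\begin{proposition}\label{prop:semi}
If the plane permutation $\sigma$ corresponds to the semi-Baxter permutation $\sigma'$, then $\sigma'$ has a decreasing subsequence of length $\LIS(\sigma)$. Hence the longest decreasing subsequence of a uniform semi-Baxter permutation satisfies the second bound in eq.~\eqref{eq:order} with $\alpha=5/8$.
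\end{proposition}

\begin{proof}
Let $\sigma''$ be the complement of $\sigma$. We recall from~\cite{BGRR} how $\sigma'$ and $\sigma''$ grow by insertions on the right. At each stage they have the same number of active sites, and the same number $h$ of these lie below the last point. The new point goes to the $s$th active site from the bottom, with the same $s$ in both, and splits this site in two. If $s\geq h$, no site is deactivated. If $s<h$, only one site between the new point and the previous one stays active: the lowest in $\sigma'$, and the highest in $\sigma''$.

Define the rank $r$ of a point as the number of active sites below it. The new point has rank $s$, and it lies below an old point exactly when $s\leq r$. If $s\geq h$, the ranks $r\geq s$ increase by $1$ in both permutations. If $s<h$, then in both permutations the ranks $r<s$ are unchanged and the ranks $r\geq h$ become $r-h+s+1$. The remaining ranks become $s+1$ in $\sigma'$, and $s$ in $\sigma''$.

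These updates are non-decreasing in $r$, and the one for $\sigma'$ dominates the one for $\sigma''$. By induction, each point has at least as large a rank in $\sigma'$ as in $\sigma''$. So every pair of positions forming an inversion of $\sigma''$ forms an inversion of $\sigma'$.
\end{proof}

\section{Strong-Baxter permutations}\label{sec:strong}

\subsection{Strong-Baxter permutations as bipolar orientations}

Say that an edge $e$ of a map is \emph{to the left of} an edge $e'$ if one can go from $e$ to $e'$ by repeatedly moving from an edge on the left side of an inner face to an edge on its right side. This relation has no cycle, because the dual of a bipolar orientation is acyclic.

Bonichon, Bousquet-M\'elou and Fusy~\cite{BBF} give a bijection from Baxter permutations of size $n$ to maps with $n$ edges, under which points correspond to edges. One point is south-west of another exactly when the first edge precedes the second on a directed path. A quarter turn of the diagram corresponds to duality, so one point is north-west of another exactly when the first edge is to the left of the second. In particular, $\LIS$ corresponds to the height.

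\begin{lemma}\label{lem:strong}
A Baxter permutation is strong-Baxter if and only if every inner face of its map has a side consisting of a single edge.
\end{lemma}

\begin{proof}
In the construction of Section~\ref{sec:review}, the index $t$ of the edges $e_t$ increases along directed paths. It also increases from the left side of a face to its right side. So $e_0,e_1,\dots$ lists the points in order of position.

Suppose that some face has two sides with at least two edges each. The last two edges of its left side and the first two of its right side form a pattern $3412$. The two middle ones are consecutive active edges. So the permutation contains $3\underline{41}2$.

Conversely, let $\sigma_i\sigma_j\sigma_{j+1}\sigma_k$ be an occurrence of $3\underline{41}2$. Every value from $\sigma_k$ to $\sigma_i$ lies before position $j$ or after position $j+1$. We may therefore choose the occurrence so that $\sigma_i=\sigma_k+1$. Call the four edges $g_3,g_4,g_1,g_2$, in this order.

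No point lies between $g_4$ and $g_1$ in the north-west order, so they are on the left and right sides of a face $f$. Likewise, $g_3$ and $g_2$ are on the left and right sides of a face $f'$. Since $g_3$ is to the left of $g_1$, the dual contains a directed path, possibly empty, from $f'$ to $f$. Since $g_4$ is to the left of $g_2$, it contains one from $f$ to $f'$. Hence $f=f'$, and both sides of this face have at least two edges.
\end{proof}

\subsection{The strong-Baxter exponent}

\begin{proof}[Proof of Theorem~\ref{thm:perm}(ii)]
Take a map as in Lemma~\ref{lem:strong}, and join its poles by two new edges, one on each side. This preserves the height and the condition on faces, and it can be undone. So strong-Baxter permutations of size $n$ correspond bijectively to the maps of outer type $(0,0)$ with $n+2$ edges whose face types all satisfy $ij=0$.

Let $\mu=\xi^{-2}+(1+\xi)/(1-\xi)=6.729\ldots$, which is the growth constant found in~\cite{BGRR}. Put
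\[p=\xi^{-2}/\mu,\qquad p_{i,0}=p_{0,i}=\xi^i/\mu\quad(i\geq0).\]
This law is centered because $\sum i\xi^i=\xi/(1-\xi)^2=\xi^{-2}$, and it is regular. The words $(0,2k)\,\SE^k$ show that the origin is free, and symmetrically it is free for the reversed walk. Each allowed step $(x,y)$ has probability $\xi^{y-x}/\mu$. So the maps above all have the same weight, and Theorem~\ref{thm:main} applies in case (E).

We have $\EE X_1Y_1=-p$ and
\[\EE X_1^2=\EE Y_1^2=p\Big(1+\frac{1+\xi}{1-\xi}\Big)=\frac{2p}{1-\xi}.\]
Hence $\cos\theta=(1-\xi)/2$, which gives the stated value of $\alpha$.

Finally, $2\cos\theta=1-\xi$ is a root of $y^3-2y^2+3y-1$. This polynomial is irreducible over $\mathbb Q$ and has only one real root. If $\theta/\pi$ were rational, all conjugates of $2\cos\theta$ would be real. So $\theta/\pi$ is irrational. Since $(-1)^{\theta/\pi}=e^{i\theta}$ is algebraic, the Gelfond--Schneider theorem shows that $\theta/\pi$ is transcendental, and therefore so is $\alpha$.
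\end{proof}

\end{document}
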